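\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\BS}{\operatorname{BS}}

\title[Conjugacy separability of ascending HNN-extensions]{Conjugacy separability of ascending HNN-extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated subgroup of an ascending HNN-extension of a free group is conjugacy separable. We deduce that twisted conjugacy classes of free group endomorphisms are separable.
\end{abstract}

\maketitle

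\section{Introduction}
A group is \emph{conjugacy separable} if any two non-conjugate elements have non-conjugate images in some finite quotient. A finitely presented group with this property has decidable Conjugacy Problem, since one can search in parallel for a conjugator and for a finite quotient which rules one out \cite{Mostowski}.

An injective endomorphism $\phi$ of a free group $F$ determines the \emph{ascending HNN-extension}
\begin{equation}\label{eq:HNN}
F\ast_\phi=\langle F,t\mid t^{-1}xt=\phi(x),\ x\in F\rangle .
\end{equation}
For $F$ finitely generated, Borisov and Sapir proved that $F\ast_\phi$ is residually finite \cite{BS}, and Logan solved its Conjugacy Problem \cite{Logan}. Our main theorem strengthens both results.

\begin{theorem}[Theorem \ref{thm:body} and Corollary \ref{cor:subgroups}]\label{thm:main}
Ascending HNN-extensions of finitely generated free groups are conjugacy separable. More generally, every finitely generated subgroup of an ascending HNN-extension of a free group, of any rank, is conjugacy separable.
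\end{theorem}

We do not use Logan's algorithm, so this gives a new proof of his theorem.

\p{Free-by-cyclic groups}
The closest earlier result is the theorem of Dahmani, Hughes, Kudlinska and Touikan that finitely generated free-by-cyclic groups are conjugacy separable \cite{DHKT}. It covers the case of $\phi$ surjective, and we use it as a base case of an induction. We also follow their strategy of combining Dehn fillings, fillings of the vertex groups of a splitting, and separability of double cosets of cyclic subgroups.

Non-surjective maps bring two new difficulties. The group may contain $\BS(1,d)$ with $|d|\geq2$, and so have non-separable cyclic subgroups. Moreover, the cubulation theorem of Hagen and Wise for non-surjective maps requires an irreducible transition matrix \cite{HW}. We deal with both by treating one stratum at a time.

Logan's theorem has been extended in other directions, to the base groups $F_n\times F_m$ \cite{Carvalho} and $F_n\times\Z^m$ \cite{CD}, and Martino has solved the Conjugacy Problem for mapping tori of automorphisms of torsion-free one-ended hyperbolic groups \cite{Martino}. These results concern decidability rather than separability.

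\p{One-relator groups}
The group $\langle a,t\mid t^2at^{-2}=a^2\rangle$ of Dru\c{t}u and Sapir is residually finite but not linear \cite{DS}. Its conjugacy separability is recorded as open in \cite[Section 7]{Logan}. It is an ascending HNN-extension of a free group of rank two, so Theorem \ref{thm:main} settles this question.

\p{Dynamics of endomorphisms}
For an endomorphism $\psi$ of a group $H$, we call $u,v\in H$ \emph{$\psi$-twisted conjugate} if $u=x^{-1}v\psi(x)$ for some $x\in H$. Logan showed that the hypothesis of the next theorem is decidable \cite[Theorem 1.2]{Logan}. We show that it is always witnessed by a finite group.

\begin{theorem}[Section \ref{sec:dynamics}]\label{thm:dynamics}
Let $\phi$ be any endomorphism of a finitely generated free group $F$, let $n\geq0$, and let $u,v\in F$. Suppose that there are no $p,q\geq0$ for which $\phi^p(u)$ is $\phi^n$-twisted conjugate to $\phi^q(v)$. Then $F$ has a finite quotient, on which $\phi$ induces an automorphism, in which the same holds for the images of $u$ and $v$. In particular, $\phi$-twisted conjugacy classes are closed in the profinite topology of $F$.
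\end{theorem}

\p{Outline of the paper}
The proof is by induction on $\rk(F)$. In Section \ref{sec:heights} we introduce a property (E), which is carried through the induction, and treat the base cases. In Section \ref{sec:splittings} we prove a combination theorem for certain cyclic splittings. In Section \ref{sec:tree} we use Mutanguha's expanding immersions \cite{Mutanguha} to show that, in the remaining cases, $F\ast_\phi$ either has such a splitting or is relatively hyperbolic, with vertex or peripheral groups of smaller rank. In Section \ref{sec:filling} we show that the relatively hyperbolic groups have virtually special Dehn fillings. Sections \ref{sec:main} and \ref{sec:dynamics} prove Theorems \ref{thm:main} and \ref{thm:dynamics}, and Section \ref{sec:DS} returns to the Dru\c{t}u--Sapir group.

\section{Heights and exponents}\label{sec:heights}
In this section we set up the induction and prove its base cases. From now on $F$ is finitely generated and $G=F\ast_\phi$.

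The presentation \eqref{eq:HNN} also makes sense when $\phi$ is not injective, and then defines the \emph{mapping torus} of $\phi$. The kernel of the map from $F$ to this group is $J=\bigcup_n\ker\phi^n$. The ranks of the groups $\phi^n(F)$ stabilise and free groups of finite rank are Hopfian, so $J=\ker\phi^n$ for large $n$. Thus the \emph{stable quotient} $F/J$ is free of finite rank, and the mapping torus is an ascending HNN-extension of it. All these groups are torsion-free, and they are residually finite \cite{BS}.

\p{Heights}
The \emph{height} is the homomorphism $\chi:G\to\Z$ with $\chi(F)=0$ and $\chi(t)=1$. Its kernel $K$ is the ascending union of the groups $F^{(j)}=t^jFt^{-j}$, and each element of $G$ has the form $t^ixt^{-j}$ with $x\in F$ and $i,j\geq0$. Elements of different heights are non-conjugate in a finite cyclic quotient.

Let $\A_r$ be the class of ascending HNN-extensions of free groups of rank at most $r$, each equipped with a non-zero multiple of its height. Subgroups of $G$ are always equipped with the restriction of $\chi$. For example, $G[m]:=\chi^{-1}(m\Z)=F\ast_{\phi^m}$ lies in $\A_{\rk(F)}$.

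\begin{lemma}\label{lem:subgroup}
Let $H\leq G$ with $\chi(H)\neq0$. For all large $j$, the group $H$ is an ascending HNN-extension of $H\cap F^{(j)}$, and $\chi|_H$ is a multiple of its height.
\end{lemma}

\begin{proof}
Choose $\tau\in H$ whose height $m>0$ generates $\chi(H)$. For every large $j$ we can write $\tau=t^{j+m}xt^{-j}$ with $x\in F$, and so $\tau F^{(j)}\tau^{-1}=F^{(j+m)}$. Hence $H\cap K$ is the ascending union of the groups $\tau^n(H\cap F^{(j)})\tau^{-n}$, and $H=(H\cap K)\rtimes\langle\tau\rangle$.
\end{proof}

\p{Fillings}
Suppose that $G$ acts on a set $V$ with finitely many orbits, and that each stabiliser $P_y$, $y\in V$, lies in some $\A_r$. Put $K_y=P_y\cap K$. For $l\geq1$, let $N_y^l$ be the intersection of $K_y$ with all subgroups of index at most $l$ in $P_y$. These groups generate a normal subgroup $N^l$ of $G$, and the \emph{$l$-th filling} is $\bar G_l=G/N^l$. Bars denote images in a filling, and we drop $l$ when it is fixed.

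The height descends to $\bar G_l$, and $K_y/N^l_y$ is finite. The groups $N^l_y$ decrease with $l$ and have trivial intersection. Every finite quotient of $P_y$ factors through $P_y/N^l_y$ for all large $l$, and so every finite quotient of $G$ factors through $\bar G_l$ for all large $l$.

\p{Profinite exponents}
We regard a residually finite group as a subgroup of its profinite completion, where $a^\mu$ is defined for $\mu\in\widehat\Z$. We say that $G$ has \emph{property (E)} if the following holds.
\begin{itemize}
\item[(E)] Let $a,b\in G$ satisfy $\chi(a)=\chi(b)\neq0$ and $a^m\neq b^m$ for all $m\geq1$. If $\mu\in\widehat\Z$ and $a^{-\mu}b^\mu\in G$, then $\mu\in\Z$.
\end{itemize}
This is a form of separability for the double coset $\langle a\rangle\langle b\rangle$. Note that if $u=a^{-\mu}b^\mu$ lies in $G$ then so does $a^{-\mu}ba^\mu=ubu^{-1}$, whence
\begin{equation}\label{eq:conj}
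a^{-\mu}ka^\mu\in G\quad\text{for all }k\in\langle a,b\rangle .
\end{equation}
The next lemma is an instance of Minasyan's centraliser condition \cite{Minasyan}.

\begin{lemma}\label{lem:exponent}
Let $H\in\A_r$, and suppose that $H[m]$ is conjugacy separable for all $m\geq1$. Let $a,k\in H$ satisfy $\chi(a)\neq0$ and $C_H(k)\leq\ker\chi$. If $\mu\in\widehat\Z$ and $a^{-\mu}ka^\mu\in H$, then $\mu\in\Z$.
\end{lemma}

\begin{proof}
Put $k'=a^{-\mu}ka^\mu$. Given $m$, write $\mu=\rho+m\nu$ with $\rho\in\Z$ and $\nu\in\widehat\Z$. The elements $a^{-\rho}ka^\rho$ and $k'$ have height zero, and they are conjugate by $(a^m)^\nu$ in the profinite completion of $H[m]$. So they are conjugate in $H[m]$. Hence $k'=g_m^{-1}kg_m$ for some $g_m\in H$ with $\chi(g_m)\equiv\mu\chi(a)\pmod m$. As $g_mg_1^{-1}$ centralises $k$, we have $\chi(g_m)=\chi(g_1)$ for all $m$. Therefore $\mu\chi(a)=\chi(g_1)\in\Z$, and $\mu\in\Z$ because $\widehat\Z/\Z$ is torsion-free.
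\end{proof}

\begin{lemma}\label{lem:base}
If $\phi$ is surjective or $\rk(F)\leq1$, then $G$ is conjugacy separable and has property (E).
\end{lemma}

\begin{proof}
Let $a,b,\mu$ satisfy the hypotheses of (E).

Suppose that $\phi$ is surjective. Finitely generated free-by-cyclic groups are conjugacy separable \cite[Theorem A]{DHKT}, so it remains to prove (E). Let $H=\langle G,s\mid s^{-1}as=b\rangle$, and extend $\chi$ by $\chi(s)=0$. The kernel of $\chi$ acts cocompactly on the Bass--Serre tree of $H$, with trivial edge stabilisers and with vertex stabilisers conjugate to $F$. It is therefore free of finite rank, and every $H[m]$ is conjugacy separable by \cite{DHKT} again. An element centralising $s$ acts on the axis of $s$ by a translation, so after multiplication by a power of $s$ it fixes this axis pointwise. It is then conjugate into $\langle a\rangle\cap\langle b\rangle=1$. Thus $C_H(s)=\langle s\rangle$. Since $a^{-\mu}s^{-1}a^\mu=a^{-\mu}b^\mu s^{-1}\in H$, Lemma \ref{lem:exponent} gives $\mu\in\Z$.

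Otherwise $G=\BS(1,d)$ with $|d|\geq2$. The groups $G[m]=\BS(1,d^m)$ are conjugacy separable \cite[Theorem 10]{Moldavanskii}. The element $k=b^{-1}a$ of $K\cong\Z[1/d]$ is non-trivial, so $C_G(k)=K$. Now apply \eqref{eq:conj} and Lemma \ref{lem:exponent}.
\end{proof}

\section{Vertical splittings}\label{sec:splittings}
In this section we prove a combination theorem. A \emph{vertical splitting} of $G$ is a cocompact action, without inversions, on a simplicial tree $S$ such that each edge stabiliser is non-trivial and meets $K$ trivially. So edge stabilisers are infinite cyclic, and each contains at most one element of any given height.

Fix a vertical splitting whose vertex stabilisers $P_v$ lie in some $\A_r$, and form the fillings associated to the vertex set of $S$. Since $N_v$ meets the edge groups trivially, $\bar G$ is the fundamental group of the graph of groups obtained by replacing each $P_v$ with $P_v/N_v$ and keeping the edge groups. Its Bass--Serre tree is $\bar S=S/N$.

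Two distinct edges at $v$ have the same image in $\bar S$ exactly when an element of $N_v$ takes one to the other. At most one element of $K_v$ does this, and it lies outside $N_v^l$ for large $l$. A locally injective map of trees is injective. Hence any given finite subtree of $S$ embeds in $\bar S$ for all large $l$, and so does the axis of any given hyperbolic element.

\begin{lemma}\label{lem:filledsplitting}
Each $\bar G_l$ is conjugacy separable.
\end{lemma}

\begin{proof}
Each vertex stabiliser of $\bar S$ is finite-by-$\Z$, so we can equivariantly choose in it a central infinite cyclic subgroup $Z_v$ of finite index. Edge stabilisers have finite index in the adjacent vertex stabilisers. By cocompactness, there is $n\geq1$ such that each $Z_v$ contains an element $z_v$ of height $n$ which fixes all edges at $v$. Adjacent vertices give the same element, so $z=z_v$ is independent of $v$ and is central in $\bar G$.

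The group $\bar G/\langle z\rangle$ acts cocompactly on $\bar S$ with finite stabilisers. It is therefore finitely generated and virtually free, and so conjugacy separable \cite{Dyer}. As $\chi(z)\neq0$, non-conjugate elements of $\bar G$ of equal height remain non-conjugate in $\bar G/\langle z\rangle$.
\end{proof}

\begin{proposition}\label{prop:splitting}
If every $P_v$ is conjugacy separable and has property (E), then $G$ is conjugacy separable.
\end{proposition}

\begin{proof}
Suppose that $g,h\in G$ have conjugate images in $\bar G_l$ for all $l$. By Lemma \ref{lem:filledsplitting}, it suffices to show that they are conjugate in $G$. They have the same height. As axes embed in $\bar S$ for large $l$, they are either both elliptic or both hyperbolic.

\emph{Elliptic elements.} We may assume that $g$ and $h$ lie in vertex groups of the quotient graph of groups. Let $\Omega$ be the finite set consisting of $g$, $h$, and the images in the vertex groups of all edge group elements of height $\chi(g)$, each labelled by its vertex. By Bass--Serre theory, conjugacy in $G$ is the equivalence relation on $\Omega$ generated by conjugacy within a vertex group and by the identifications across edges. The same description holds in $\bar G_l$. The vertex groups are conjugacy separable, so for large $l$ two elements of $\Omega$ at the same vertex $v$ are conjugate in $P_v/N^l_v$ only if they are conjugate in $P_v$. The two relations then agree, and $g$ is conjugate to $h$.

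\emph{Hyperbolic elements.} We pass freely to subsequences of $l$. Choose $x_l\in G$ with $\bar x_l^{-1}\bar g\bar x_l=\bar h$ in $\bar G_l$, and fix an edge $e$ on the axis of $h$. Then $\bar x_l\bar e$ lies on the axis of $\bar g$. After multiplying $x_l$ on the left by a power of $g$, we may assume that $\bar x_l\bar e$ is the image of an edge $xe$, with $x\in G$ independent of $l$. Replace $g$ by $x^{-1}gx$ and $x_l$ by $x^{-1}x_l$. Now $\bar x_l$ fixes $\bar e$, so $\bar x_l=\bar a^{i_l}$, where $a$ generates the stabiliser of $e$.

Let $e=e_0,e_1,\ldots,e_k=ge$ be the reduced edge path from $e$ to $ge$. Choose non-trivial elements $c_j$ fixing $e_j$, all of the same height. Raising them to a common power, we may assume that for each $j$ either $c_j=c_{j+1}$, or $c_j^m\neq c_{j+1}^m$ for all $m\geq1$. Write $c_0=a^d$. We may assume that $i_l=d\nu_l+\rho$ with $\rho$ constant, and that the integers $\nu_l$ converge to some $\nu\in\widehat\Z$. Replacing $h$ by $a^\rho ha^{-\rho}$, we obtain
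\begin{equation}\label{eq:cgc}
\bar c_0^{\,-\nu_l}\,\bar g\,\bar c_0^{\,\nu_l}=\bar h\quad\text{in }\bar G_l .
\end{equation}
In the limit, $c_0^{-\nu}gc_0^\nu=h$ in $\widehat G$. If all the $c_j$ are equal then $c_0=c_k=gc_0g^{-1}$, and so $g=h$.

Otherwise, let $j$ be least with $c_j\neq c_{j+1}$, and let $v$ be the vertex shared by $e_j$ and $e_{j+1}$. Take $l$ so large that the subtree spanned by $e$, $ge$ and $he$ embeds in $\bar S$. By \eqref{eq:cgc}, the element $\bar c_0^{\,-\nu_l}=\bar c_j^{\,-\nu_l}$ takes the path from $\bar e$ to $\bar g\bar e$ to the path from $\bar e$ to $\bar h\bar e$, and it fixes $\bar e_0,\ldots,\bar e_j$. So the path from $e$ to $he$ begins $e_0,\ldots,e_j,e'$, where $e'$ is an edge at $v$ and $e'=n_lc_j^{-\nu_l}e_{j+1}$ for some $n_l\in N_v^l$. The element
\[
p=n_l\,c_j^{-\nu_l}c_{j+1}^{\nu_l}
\]
lies in $K_v$ and takes $e_{j+1}$ to $e'$. There is at most one such element, so $p$ is independent of $l$. In the limit, $p=c_j^{-\nu}c_{j+1}^\nu$ in $\widehat{P_v}$. Property (E) for $P_v$ gives $\nu\in\Z$, and hence $g$ and $h$ are conjugate in $G$.
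\end{proof}

\section{The limit tree}\label{sec:tree}
In this section we show that $G$ either has a vertical splitting or is relatively hyperbolic. Here and in Section \ref{sec:filling} we assume:
\begin{itemize}
\item[($*$)] $r=\rk(F)\geq2$, the map $\phi$ is not surjective, and $\phi(F)$ lies in no proper free factor of $F$.
\end{itemize}

\subsection{Construction}
A \emph{free splitting} of $F$ is a minimal action on a simplicial tree, other than a point, with trivial edge stabilisers. It has finitely many orbits of edges, and its vertex stabilisers $F_v$ are proper free factors. A self-map $f$ of the tree is \emph{$\phi$-equivariant} if $f(xp)=\phi(x)f(p)$ for all $x\in F$ and all points $p$. We start from the structure theorem of \cite{Mutanguha}, which is summarised in the Overview of that paper.

\begin{theorem}[Mutanguha]\label{thm:Mutanguha}
Let $\phi$ be an injective, non-surjective endomorphism of a free group $F$ of finite rank at least two. Then there are a free splitting $T^0$ of $F$ and an injective $\phi$-equivariant map $f_0:T^0\to T^0$, taking vertices to vertices, such that for every edge $e$ the number of edges in $f_0^n(e)$ is unbounded as $n\to\infty$.
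\end{theorem}

We keep only a top stratum of $f_0$.

\begin{lemma}\label{lem:collapse}
There are a free splitting $T$ obtained by collapsing edges of $T^0$, an invariant metric on $T$, a number $\lambda\geq1$, and a $\phi$-equivariant map $f:T\to T$ which takes vertices to vertices, multiplies all distances by $\lambda$, and has irreducible transition matrix. If $\lambda=1$ then $f$ takes edges to edges.
\end{lemma}

\begin{proof}
Form the directed graph whose nodes are the orbits of edges of $T^0$, with an arrow from $Fe$ to $Fe'$ whenever $f_0(e)$ crosses an edge of $Fe'$. Every node has an incoming arrow. Indeed, if $f_0(T^0)$ missed an orbit of edges, then $\phi(F)$ would fix a vertex of the free splitting obtained by collapsing all other orbits, contrary to ($*$).

Choose a strongly connected component $E$ which no arrow enters from outside. Then $E$ contains a directed cycle, and the edges outside $E$ form an $f_0$-invariant subforest. Collapse each component of this subforest to get $T$. The induced map on vertices sends the endpoints of each edge to distinct vertices; let $f$ send the edge to the arc between them. As $f_0$ is injective, and collapsing takes reduced paths to reduced paths, $f$ is injective. Its transition matrix is irreducible and non-zero. Use a Perron--Frobenius eigenvector, with eigenvalue $\lambda$, to assign lengths to edges, and make $f$ linear on edges. If $\lambda=1$ then the matrix is a permutation matrix.
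\end{proof}

Let $Y$ be the direct limit of $T\xrightarrow{f}T\xrightarrow{f}\cdots$, with the metric on the $n$-th copy scaled by $\lambda^{-n}$. This is the usual limit tree of a train track map. The action of $F$ extends to an action of $G$ in which $t^{-1}$ restricts to $f$ on $T$. Thus $Y$ is an $\mathbb R$-tree, it is the ascending union of the subtrees $t^nT$, and $g\in G$ multiplies distances by $\lambda^{-\chi(g)}$.

Let $V\subset Y$ be the set of $G$-translates of vertices of $T$. It contains all branch points of $Y$, and all points fixed by a non-trivial element of $K$. As before, $P_y$ is the stabiliser of $y\in V$ and $K_y=P_y\cap K$. Arcs are always non-degenerate.

\begin{lemma}\label{lem:Y}
\leavevmode
\begin{enumerate}
\item\label{Y:arc} The group $K$ acts on $Y$ by isometries, and no non-trivial element of $K$ fixes an arc pointwise.
\item\label{Y:dir} There are finitely many $G$-orbits of directions at points of $V$, and each such direction is fixed by an element of non-zero height.
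\item\label{Y:stab} For each $y\in V$ we have $P_y\in\A_{r-1}$.
\item\label{Y:cent} If $k\in K$ fixes no point of $Y$, then $C_G(k)\leq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After translating by a power of $t$, the element lies in $F$ and the arc lies in $T$.

(2) Each such direction is a translate of a direction $\delta$ of $T$ at a vertex, and these form finitely many $F$-orbits. So $f^i(\delta)=xf^j(\delta)$ for some $i\neq j$ and $x\in F$, and then $t^ixt^{-j}$ fixes $\delta$.

(3) By (2), Lemma \ref{lem:subgroup} applies to $P_y$. For large $j$ the point $v=t^{-j}y$ is a vertex of $T$, and $P_y\cap F^{(j)}$ is conjugate to the proper free factor $F_v$.

(4) We may assume that $k\in F$. Then $k$ is hyperbolic in $T$, and hence in $T^0$. The map $f_0^n$ takes the axis of $k$ to that of $\phi^n(k)$, so the translation lengths of the elements $\phi^n(k)$ in $T^0$ are unbounded. If $t^ixt^{-j}$ centralises $k$, then $x^{-1}\phi^i(k)x=\phi^j(k)$. For $i\neq j$ this would make these lengths eventually periodic, so $i=j$.
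\end{proof}

\subsection{Overlaps}
Suppose that $\lambda>1$. To a coset $w=gF$ we associate the simplicial tree $T_w=gT\subset Y$, the \emph{level} $n(w)=\chi(g)$, and the \emph{parent} $w^+=gtF$. Then $T_w\subset T_{w^+}$, and each edge of $T_w$ is an edge path in $T_{w^+}$. Write $w\leq z$ if $z$ is an ancestor of $w$, allowing $z=w$. Any two cosets $w,w'$ have a least common ancestor, whose level we denote by $m(w,w')$.

Write $|s|$ for the length of an arc $s$ in $Y$, and let $L_0$ and $L_1$ be the least and greatest lengths of edges of $T$. The edges of $T_w$ have lengths between $L_0\lambda^{-n(w)}$ and $L_1\lambda^{-n(w)}$.

The following dichotomy plays the role of the pullback arguments of Kapovich \cite{Kapovich} and Mutanguha \cite{Mutanguha}.

\begin{lemma}\label{lem:overlap}
If $\lambda>1$ then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is a line $\ell\subset Y$ which is the axis of elements of $K$ with arbitrarily small positive translation length.
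\item[(b)] There is a constant $C$ such that $|s\cap s'|\leq C\lambda^{-m(w,w')}$ for all cosets $w,w'$ and all edges $s$ of $T_w$ and $s'$ of $T_{w'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (b) fails. Given a large $C$, choose $w,w',s,s'$ with $|s\cap s'|>C\lambda^{-m}$, where $m=m(w,w')$. Let $n$ be the least integer with $|s\cap s'|\geq2L_1\lambda^{-n}$. Then $n>n(w),n(w')$, and minimality gives $\lambda^{m-n}>C/(2L_1\lambda)$. Let $u$ and $u'$ be the ancestors of $w$ and $w'$ at level $n$. Then $m(u,u')=m$, and $s\cap s'$ contains an edge of $T_u$, which therefore lies in $T_{u'}$.

Translate $u$ to the coset $F$ and let $C\to\infty$. Since $m-n\to\infty$ and $T$ has finitely many orbits of edges, we obtain an edge $e$ of $T$ and elements $k_1,k_2,\ldots$ of $K$, in distinct left cosets of $F$, with $e\subset k_iT$ for all $i$.

Each arc $k_i^{-1}e\subset T$ has a subarc of length $L_0/2$ inside a single edge. Changing $k_i$ within its coset and passing to a subsequence, we may assume that this edge does not depend on $i$. By compactness, we may further assume that it contains an arc $J$ with $k_iJ\subset e$ for all $i$, and that the isometric embeddings $k_i:J\to e$ converge and all induce the same orientation.

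So there is an arc $I\subset e$ which, for large $i$, the non-trivial element $\gamma_i=k_{i+1}k_i^{-1}$ slides along $e$ by a distance $\epsilon_i\to0$. By Lemma \ref{lem:Y}(\ref{Y:arc}) we have $\epsilon_i\neq0$, so $\gamma_i$ is hyperbolic with translation length $\epsilon_i$. For large $i$ and $j$, the commutator $[\gamma_i,\gamma_j]$ fixes a subarc of $I$ and is therefore trivial. Commuting hyperbolic isometries have the same axis, and (a) follows.
\end{proof}

\begin{lemma}\label{lem:vertical}
If $\lambda=1$, or if $\lambda>1$ and Lemma \ref{lem:overlap}(a) holds, then $G$ has a vertical splitting whose vertex stabilisers lie in $\A_{r-1}$.
\end{lemma}

\begin{proof}
If $\lambda=1$ then $Y$ is a simplicial tree with vertex set $V$, on which $G$ acts simplicially. By Lemma \ref{lem:Y}, its barycentric subdivision is the required splitting. The new vertices have infinite cyclic stabilisers, as $K$ is torsion-free.

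Now let $\ell$ be as in (a). If two translates of $\ell$ share an arc, then sufficiently short translations along them have a commutator fixing a subarc. These translations commute, so the two lines coincide. Thus distinct translates of $\ell$ meet in at most one point.

Since $\lambda>1$, the line $\ell$ contains an edge of $t^nT$ for large $n$, so a translate of $\ell$ contains an edge of $T$. By irreducibility, every edge of $T$ lies in a translate of $\ell$. Hence every arc of $Y$ is covered by finitely many translates of $\ell$.

These two facts say that the translates of $\ell$ form a transverse covering of $Y$. Let $S$ be the bipartite graph whose vertices are these lines and the points lying on at least two of them, with edges given by incidence. Then $S$ is a tree \cite[Section 4]{Guirardel}. It has an edge, because $F$ is non-abelian and so $Y\neq\ell$.

The points of $Y$ which are vertices of $S$ are branch points, so they lie in $V$. A direction at such a point $y$ along one of the lines $\ell'$ determines the edge $(\ell',y)$. By Lemma \ref{lem:Y}(\ref{Y:dir}), there are finitely many orbits of edges, and each edge is fixed by an element of non-zero height. If $k\in K$ fixes the edge $(\ell',y)$, then $k^2$ fixes $\ell'$ pointwise and so $k=1$. Thus $S$ is a vertical splitting.

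The stabilisers of points lie in $\A_{r-1}$ by Lemma \ref{lem:Y}(\ref{Y:stab}). If $B$ is the stabiliser of a line, then $B\cap K$ is torsion-free and acts faithfully on that line by isometries, so it is abelian. Hence each $B\cap F^{(j)}$ is cyclic, and $B\in\A_1\subset\A_{r-1}$ by Lemma \ref{lem:subgroup}.
\end{proof}

\subsection{Relative hyperbolicity}
We use the following criterion of Mart\'inez-Pedroza \cite{MP}. Suppose that a group acts cocompactly on a connected combinatorial $2$-complex, with finite edge stabilisers and finitely generated vertex stabilisers. Suppose also that every integral $1$-cycle $\gamma$ bounds an integral $2$-chain $c$ with $\|c\|\leq C'\|\gamma\|$, where $C'$ is a constant and $\|\cdot\|$ is the $\ell^1$-norm. Then the group is hyperbolic relative to the stabilisers of a set of representatives for the orbits of vertices.

For related results, obtained from combination theorems under other hypotheses, see \cite{Mutanguha,Krishna}.

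\begin{proposition}\label{prop:relhyp}
If $\lambda>1$ and Lemma \ref{lem:overlap}(b) holds, then $G$ is hyperbolic relative to the groups $P_y$, where $y$ runs over representatives for the $G$-orbits in $V$.
\end{proposition}

\begin{proof}
Define a $2$-complex $X$ with vertex set $V$ as follows. For each coset $w$ and each edge $s$ of $T_w$, there is an edge $(w,s)$ joining the endpoints of $s$. There is also a $2$-cell $D(w,s)$ bounded by $(w,s)$ and the edge path of $T_{w^+}$ which subdivides $s$. The complex $X$ is connected, and $G$ acts on it cocompactly with trivial edge stabilisers.

Every $1$-cycle is a sum of closed edge paths whose lengths add up to its norm. So it suffices to fill a closed edge path $\gamma=(w_1,s_1)\cdots(w_q,s_q)$ by a $2$-chain of norm at most $C'q$.

Let $z$ be a common ancestor of the $w_i$. For $w\leq z$, let $c_w$ be the $1$-chain in $T_w$ obtained by subdividing and summing the oriented arcs $s_i$ with $w_i\leq w$. Only finitely many $c_w$ are non-zero, and $c_z=0$ because it is a cycle in a tree. Writing $c_w(s)$ for the coefficient of $s$ in $c_w$, put
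\[
c=\sum_{w<z}\ \sum_s c_w(s)\,D(w,s).
\]
The boundary of this sum telescopes to give $\partial c=\gamma$, and $\|c\|=\sum_{w<z}\|c_w\|$.

View $s_1\cdots s_q$ as a closed edge path in the tree $T_z$. Successively cancelling backtracks pairs each of its edges with an oppositely oriented one, and this pairing is non-crossing with respect to the cyclic order. No two edges of the same arc $s_i$ are paired. For $i<j$, let $\delta_{ij}$ be the total length of the edges of $s_i$ which are paired with edges of $s_j$, and put $m_{ij}=m(w_i,w_j)$. Then
\[
\delta_{ij}\leq|s_i\cap s_j|\leq C\lambda^{-m_{ij}}.
\]
The pairs with $\delta_{ij}>0$ are the edges of a simple outerplanar graph on $q$ vertices, so there are at most $2q$ of them.

Fix $w<z$. The sum $\sum_s|c_w(s)|\,|s|$ is unchanged when we subdivide $c_w$ to a chain in $T_z$. There, paired edges of $s_i$ and $s_j$ cancel whenever both $w_i\leq w$ and $w_j\leq w$. Therefore
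\[
L_0\lambda^{-n(w)}\|c_w\|\leq\sum\delta_{ij},
\]
where the sum is over the pairs for which exactly one of $w_i\leq w$ and $w_j\leq w$ holds. A given pair occurs for at most two cosets $w$ at each level below $m_{ij}$, and for no other cosets. Hence
\[
\|c\|\leq\frac1{L_0}\sum_{i<j}\delta_{ij}\,\frac{2\lambda^{m_{ij}}}{\lambda-1}\leq\frac{4C}{L_0(\lambda-1)}\,q .\qedhere
\]
\end{proof}

\section{Filling the limit tree}\label{sec:filling}
In this section we study the fillings $\bar G=\bar G_l$ associated to the set $V\subset Y$, still assuming ($*$). They turn out to be mapping tori of endomorphisms of virtually free groups. Quotients of this kind, with cyclic vertex groups, are also used by Nyberg-Brodda \cite{NB}.

\subsection{The quotient map}
For a vertex $v$ of $T$ put $M_v=F\cap N_v$, which is a normal subgroup of finite index in $F_v$. Let $M$ be the normal subgroup of $F$ generated by all the $M_v$. Then $\bar F=F/M$ is a free product of finite groups and a free group of finite rank. It acts on the tree $\bar T=T/M$ with trivial edge stabilisers and with vertex stabilisers $F_v/M_v$.

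Since $t^{-1}N_vt=N_{f(v)}$, an element $x\in F_v$ lies in $M_v$ if and only if $\phi(x)\in M_{f(v)}$. So $\phi$ induces an endomorphism $\bar\phi$ of $\bar F$ which is injective on finite subgroups, and $f$ induces a $\bar\phi$-equivariant map $\bar f:\bar T\to\bar T$. Neither map need be injective.

Every element of every $N_y$ is conjugate by a power of $t$ into some $M_v$. Hence $N$ is the normal closure of $M$, and $\bar G$ is the mapping torus of $\bar\phi$. In particular:
\begin{itemize}
\item[($\dagger$)] two elements $k,k'\in K$ have the same image in $\bar G$ if and only if, for all large $n$, the elements $t^{-n}kt^n$ and $t^{-n}k't^n$ of $F$ have the same image in $\bar F$.
\end{itemize}

\begin{lemma}\label{lem:fill}
For every $l$ the following hold.
\begin{enumerate}
\item\label{F:embed} Each $P_y/N_y$ embeds in $\bar G$.
\item\label{F:torsion} If $k\in K_y$ and $k'\in K_{y'}$ have the same non-trivial image in $\bar G$, then $y'\in Ny$.
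\item\label{F:free} There is a free normal subgroup $F'$ of finite index in $\bar F$ with $\bar\phi^{-1}(F')=F'$. The mapping torus of $\bar\phi|_{F'}$ is a subgroup of finite index in $\bar G$, and so $\bar G$ is residually finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $k\in P_y$ has trivial image then $k\in K_y$. For large $n$ the point $v=t^{-n}y$ is a vertex of $T$, and ($\dagger$) gives $t^{-n}kt^n\in F_v\cap M=M_v$. So $k\in N_y$.

(2) By ($\dagger$) we may assume that $y,y'$ are vertices of $T$, and that $k,k'$ lie in $F$ and have the same non-trivial image in $\bar F$. This image fixes only one vertex of $\bar T$, so $y'\in My$.

(3) For suitable $d$, the intersection $F''$ of all subgroups of index at most $d$ in $\bar F$ is torsion-free. It is normal, has finite index, and satisfies $\bar\phi(F'')\leq F''$. The ascending chain $\bar\phi^{-n}(F'')$ stabilises at a normal subgroup $F'$ with $\bar\phi^{-1}(F')=F'$. As $\bar\phi$ is injective on finite subgroups, $F'$ is torsion-free and hence free. Now $\bar\phi$ induces an automorphism of the finite group $Q=\bar F/F'$. This gives a surjection $\bar G\to Q\rtimes\langle t\rangle$, and the preimage of $\langle t\rangle$ is the mapping torus of $\bar\phi|_{F'}$.
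\end{proof}

\begin{lemma}\label{lem:legal}
Let $\alpha$ be an arc between two vertices of $T$. For all large $l$, and all $n\geq0$, the arc $f^n(\alpha)$ embeds in $\bar T$.
\end{lemma}

\begin{proof}
A \emph{turn} is a pair of distinct directions at a point $y\in V$. Call it \emph{bad} if an element of $N_y$ takes one direction to the other. This notion is $G$-invariant. By Lemma \ref{lem:Y}(\ref{Y:arc}), at most one element of $K_y$ takes one direction to the other, so a given turn is not bad once $l$ is large.

Each turn made by $f^n(\alpha)$ at a vertex of $T$ is the image under a power of $f=t^{-1}$ of a turn made by $\alpha$, or by $f(e)$ for some edge $e$. These lie in finitely many $G$-orbits, so for large $l$ none is bad. The map $f^n(\alpha)\to\bar T$ is then locally injective, and hence injective.
\end{proof}

\begin{lemma}\label{lem:closed}
Let $a,b\in P_y$ have the same non-zero height, and let $\mu\in\widehat\Z$. If $u=a^{-\mu}b^\mu$, computed in $\widehat G$, lies in $G$, then $u\in P_y$ and $u=a^{-\mu}b^\mu$ in $\widehat{P_y}$.
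\end{lemma}

\begin{proof}
Note that $u\in K$. Fix $l$. As $P_y/N_y$ is virtually cyclic, $\bar a^m=\bar b^m$ for some $m\geq1$. Choose an integer $\rho\equiv\mu\pmod m$. Then $\bar a^{-\mu}\bar b^\mu=\bar a^{-\rho}\bar b^\rho$ in the profinite completion of $P_y/N_y$, and so also in that of $\bar G$. Since $\bar G$ is residually finite,
\begin{equation}\label{eq:u}
\bar u=\bar a^{-\rho}\bar b^\rho\quad\text{in }\bar G .
\end{equation}

Suppose that $uy\neq y$. After conjugating by a power of $t$, we may assume that $u\in F$ and that $y$ is a vertex of $T$. Take $l$ large enough for Lemma \ref{lem:legal} to apply to the arc $[y,uy]$. Then for no $n$ does the image of $\phi^n(u)$ in $\bar F$ fix the image of $f^n(y)$ in $\bar T$. As $a^{-\rho}b^\rho\in K_y$, this contradicts \eqref{eq:u} and ($\dagger$). Hence $u\in P_y$.

By Lemma \ref{lem:fill}(\ref{F:embed}), equation \eqref{eq:u} now holds in $P_y/N^l_y$ for every $l$. So $u=a^{-\mu}b^\mu$ in every finite quotient of $P_y$.
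\end{proof}

\subsection{Virtually special fillings}
A \emph{train track map} is a self-map of a finite graph which takes vertices to vertices, and all of whose iterates take edges to non-trivial immersed paths. It is \emph{irreducible} if its transition matrix is, and \emph{expanding} if the iterated images of every edge have unbounded length. We use the following results.
\begin{enumerate}
\item[(R1)] If $G$ is hyperbolic relative to $H_1,\ldots,H_s$, and the normal subgroups $N_i\lhd H_i$ avoid a certain finite subset of $G\setminus\{1\}$, then the groups $H_i/N_i$ embed in $G/\langle\!\langle N_1,\ldots,N_s\rangle\!\rangle$, and this quotient is hyperbolic relative to them \cite[Theorem 1.1]{OsinFill}.
\item[(R2)] A group which is hyperbolic relative to hyperbolic subgroups is hyperbolic. In any relatively hyperbolic group, $H_i\cap xH_jx^{-1}$ is finite unless $i=j$ and $x\in H_i$ \cite{OsinMem}.
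\item[(R3)] In a torsion-free relatively hyperbolic group, a non-trivial element which is not conjugate into a peripheral subgroup lies in an infinite cyclic subgroup that can be added to the peripheral family \cite{OsinElem}.
\item[(R4)] If the mapping torus of an expanding irreducible train track map has hyperbolic fundamental group, then this group is virtually compact special. For $\pi_1$-injective maps this is \cite[Theorem B]{HW} combined with Agol's theorem \cite{Agol}. The general case reduces to that one, because the induced map on the stable quotient is again represented by an expanding irreducible train track map \cite[Theorem 1.1]{DKL}.
\item[(R5)] If a hyperbolic group splits as a finite graph of groups with quasiconvex edge groups, then the vertex groups are quasiconvex \cite[Proposition 1.2]{Bowditch}. If they are also virtually compact special, then so is the whole group \cite[Theorem 13.3]{Wise}.
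\item[(R6)] Virtually compact special hyperbolic groups, with or without torsion, are conjugacy separable \cite{MZ}.
\end{enumerate}

\begin{proposition}\label{prop:special}
If $\lambda>1$ and Lemma \ref{lem:overlap}(b) holds, then $\bar G_l$ is hyperbolic and virtually compact special for all large $l$.
\end{proposition}

\begin{proof}
The groups $P_y/N_y$ are virtually cyclic, so $\bar G$ is hyperbolic for large $l$ by Proposition \ref{prop:relhyp}, (R1) and (R2). Take $l$ so large that Lemma \ref{lem:legal} also applies to all edges of $T$; there are only finitely many orbits to consider.

Let $F'$ be as in Lemma \ref{lem:fill}(\ref{F:free}), and let $\theta$ be the automorphism of $Q=\bar F/F'$ induced by $\bar\phi$. The group $F'$ acts freely on $\bar T$, and $\bar f$ descends to a self-map $f'$ of the finite graph $\Gamma=\bar T/F'$. This is a train track map by Lemma \ref{lem:legal}, and it is expanding because $\lambda>1$. The group $Q$ acts freely on the edges of $\Gamma$, its orbits correspond to the $F$-orbits of edges of $T$, and $f'(qe)=\theta(q)f'(e)$.

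The map $f'$ need not be irreducible, but we claim that if $f'(e)$ crosses $e'$ then some iterated image of $e'$ crosses $e$. As $f$ is irreducible, there are $n\geq1$ and $q_0\in Q$ such that $(f')^{n-1}(e')$ crosses $q_0e$. Then $(f')^n(qe)$ crosses $\theta^n(q)q_0e$ for every $q\in Q$. The map $q\mapsto\theta^n(q)q_0$ is a permutation of the finite set $Q$ which takes $1$ to $q_0$, so some iterate of it takes $q_0$ to $1$. This proves the claim.

Hence the transition matrix of $f'$ is block diagonal with irreducible blocks, and some power $f''$ of $f'$ has a block diagonal matrix with positive blocks. Let $\Gamma_1,\ldots,\Gamma_k$ be the subgraphs corresponding to these blocks. They are connected and $f''$-invariant, they meet only in vertices, and $f''$ restricts to an expanding irreducible train track map on each. They have no vertices of valence one, since each edge occurs in the interior of an iterated image of an edge.

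Let $W$ be the topological mapping torus of $f''$, so that $\pi_1(W)$ has finite index in $\bar G$. Let $W_j$ be the mapping torus of $f''$ on $\Gamma_j$, and let $W_0$ and $W_j^0$ be the mapping tori of $f''$ on the vertex sets of $\Gamma$ and $\Gamma_j$. Then $W$ is obtained by gluing each $W_j$ to $W_0$ along $W_j^0$. Each component of $W_0$ or $W_j^0$ deformation retracts to a circle of non-zero height, so all the gluing maps are $\pi_1$-injective.

Therefore $\pi_1(W)$ splits as a finite graph of groups with infinite cyclic edge groups, whose vertex groups are the $\pi_1(W_j)$ and copies of $\Z$. Cyclic subgroups of hyperbolic groups are quasiconvex. So each $\pi_1(W_j)$ is hyperbolic by (R5), and virtually compact special by (R4). By (R5) again, $\pi_1(W)$ is virtually compact special, and hence so is $\bar G$.
\end{proof}

\begin{proposition}\label{prop:relhypCS}
Suppose that $\lambda>1$, that Lemma \ref{lem:overlap}(b) holds, and that every $P_y$ is conjugacy separable. Then $G$ is conjugacy separable.
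\end{proposition}

\begin{proof}
Let $g,h\in G$ be non-conjugate. As $G$ is residually finite, we may assume that both are non-trivial. By Proposition \ref{prop:special} and (R6), it suffices to show that they are non-conjugate in $\bar G_l$ for all large $l$.

Using (R3), add at most two infinite cyclic subgroups to the peripheral family of Proposition \ref{prop:relhyp} so that, after conjugation, $g\in H$ and $h\in H'$ for members $H,H'$ of the family. Apply (R1), taking trivial normal subgroups of the added members. For large $l$, the group $\bar G$ is hyperbolic relative to the groups $P_y/N_y$ and the added cyclic groups, and $\bar g,\bar h\neq1$. If $H=H'$, then for large $l$ the elements $\bar g,\bar h$ are also non-conjugate in $\bar H$, because $H$ is conjugacy separable.

Suppose that $\bar g=\bar x\bar h\bar x^{-1}$ for some $x\in G$. We obtain a contradiction by showing that $H=H'$ and $\bar x\in\bar H$. If $\bar g$ has infinite order, this follows from (R2). Otherwise $H=P_y$ and $H'=P_{y'}$, where $y,y'$ are among the chosen orbit representatives, and $g\in K_y$ and $xhx^{-1}\in K_{xy'}$. Lemma \ref{lem:fill}(\ref{F:torsion}) gives $y=nxy'$ for some $n\in N$. Hence $y=y'$ and $nx\in P_y$, as required.
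\end{proof}

\section{Ascending HNN-extensions of free groups}\label{sec:main}
We now complete the induction and prove Theorem \ref{thm:main}.

\begin{theorem}\label{thm:body}
Every ascending HNN-extension of a finitely generated free group is conjugacy separable and has property (E).
\end{theorem}

\begin{proof}
We prove this for $\A_r$ by induction on $r$. Lemma \ref{lem:base} covers $r\leq1$, so let $r\geq2$ and $G=F\ast_\phi\in\A_r$.

If $\phi(F)$ lies in a proper free factor $A$ of $F$, then $\phi(A)\leq A$ and $K=\bigcup_nt^nAt^{-n}$, so $G=A\ast_{\phi|_A}\in\A_{r-1}$. By this observation and Lemma \ref{lem:base}, in proving either conclusion we may assume ($*$).

We first prove conjugacy separability. If $\lambda=1$, or if $\lambda>1$ and Lemma \ref{lem:overlap}(a) holds, then it follows from Lemma \ref{lem:vertical}, the inductive hypothesis and Proposition \ref{prop:splitting}. Otherwise Lemma \ref{lem:overlap}(b) holds, and it follows from Lemma \ref{lem:Y}(\ref{Y:stab}), the inductive hypothesis and Proposition \ref{prop:relhypCS}. So every group in $\A_r$ is conjugacy separable, including each $G[m]$.

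Now let $a,b,\mu$ satisfy the hypotheses of (E). The group $L=\langle a,b\rangle\cap K$ contains $b^{-1}a$, so it is non-trivial. If some $k\in L$ fixes no point of $Y$, then $C_G(k)\leq K$ by Lemma \ref{lem:Y}(\ref{Y:cent}), and $\mu\in\Z$ by \eqref{eq:conj} and Lemma \ref{lem:exponent}.

Otherwise each non-trivial element of $L$ fixes exactly one point, by Lemma \ref{lem:Y}(\ref{Y:arc}). Two elliptic isometries with disjoint fixed sets have hyperbolic product, so $L$ fixes a unique point $y$, and $y\in V$. As $a$ and $b$ normalise $L$, they lie in $P_y$. By Lemma \ref{lem:closed}, the element $a^{-\mu}b^\mu$ of $\widehat{P_y}$ lies in $P_y$. Since $P_y\in\A_{r-1}$ has property (E), we conclude that $\mu\in\Z$.
\end{proof}

\begin{corollary}\label{cor:subgroups}
Every finitely generated subgroup $H$ of an ascending HNN-extension of a free group, of any rank, is conjugacy separable.
\end{corollary}

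\begin{proof}
Assume that $H\neq1$. By Feighn and Handel \cite[Theorem 1.2]{FH}, the group $H$ is an HNN-extension of a finitely generated free group in which one associated subgroup is a free factor. Chong and Wise proved that any such group embeds in an ascending HNN-extension $G$ of a finitely generated free group, with $G$ hyperbolic relative to $H$ \cite{CW}. As $G$ is torsion-free, $H$ is malnormal in $G$ by (R2). So non-conjugate elements of $H$ are non-conjugate in $G$, and Theorem \ref{thm:body} separates them in a finite quotient.
\end{proof}

\section{Dynamics of endomorphisms}\label{sec:dynamics}
We now translate Theorem \ref{thm:body} into a statement about iterates, using the calculation from \cite[Section 6]{Logan}.

\begin{proof}[Proof of Theorem \ref{thm:dynamics}]
Let $G$ be the mapping torus of $\phi$. It is an ascending HNN-extension of the stable quotient, so it is conjugacy separable. For $x\in F$ and $p,q\geq0$, the following identities are equivalent in $G$, and in every quotient of $G$:
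\begin{align*}
ut^{-n}&=(t^qxt^{-p})^{-1}\,vt^{-n}\,(t^qxt^{-p}),\\
\phi^p(u)&=x^{-1}\phi^q(v)\phi^n(x).
\end{align*}
If the second held in $G$, then it would hold in $F$ after applying a power of $\phi$ to both sides, contrary to hypothesis. So $ut^{-n}$ and $vt^{-n}$ are non-conjugate in $G$, and hence in some finite quotient of $G$.

Let $Q$ be the image of $F$ in this quotient. Conjugation by $t$ maps $Q$ injectively to itself, so $\phi$ induces an automorphism of $Q$. By the equivalence above, the second identity has no solution in $Q$.

For the last assertion take $n=1$, and note that $u=u\phi(u)\phi(u^{-1})$ is $\phi$-twisted conjugate to $\phi(u)$. Thus the hypothesis holds whenever $u$ and $v$ are not $\phi$-twisted conjugate.
\end{proof}

\section{The Dru\c{t}u--Sapir group}\label{sec:DS}
We finish by describing what the proof does for $G=\langle a,t\mid t^{-2}at^2=a^2\rangle$, which is the Dru\c{t}u--Sapir group with $t$ inverted. This is $F(a,b)\ast_\phi$ with $\phi(a)=b$ and $\phi(b)=a^2$.

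\begin{corollary}
The Dru\c{t}u--Sapir group is conjugacy separable, as are all its finitely generated subgroups.\qed
\end{corollary}

Here $T$ can be taken to be the Cayley tree of $F(a,b)$, with $\lambda=\sqrt2$, and the axis of $a$ satisfies Lemma \ref{lem:overlap}(a). The resulting vertical splitting is
\[
G=\langle a,s\mid s^{-1}as=a^2\rangle\ast_{s=t^2}\langle t\rangle .
\]
Logan observed that the combination theorem of Ribes, Segal and Zalesskii does not apply to this amalgam, because $\BS(1,2)$ has non-separable cyclic subgroups \cite[Section 7]{Logan}. Proposition \ref{prop:splitting} avoids this obstacle, since property (E) concerns only elements of non-zero height. For $G$ itself, conjugacy separability thus needs only that proposition and the cases $\rk(F)\leq1$ of Lemma \ref{lem:base}.

\end{document}
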